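\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\cO{\mathcal{O}}
\def\cN{\mathcal{N}}
\def\PA{{\rm P}_A}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\argmax}{arg\,max}

\title{\sf Generic determinacy and error bounds for equilibria of economies with concave utilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Debreu proved in 1970 that almost every smooth economy has finitely many competitive equilibria. Later extensions to nonsmooth preferences have needed some further hypothesis on curvature, on tameness or on the demand functions. We show that concavity alone is enough. For arbitrary concave utilities and convex technologies, almost every endowment gives a finite and odd number of equilibrium price and utility profiles. These profiles have a first-order expansion in the endowment and satisfy a H\"olderian error bound with the optimal exponent $1/2$. Their expected number is at most polylogarithmic in the range of the marginal utilities of income. The proof describes equilibria by the vectors that expose faces of perspective cones, and shows that the degenerate vectors account for a null set of economies. The finiteness of equilibrium utility profiles extends to arbitrary ordered commodity spaces when population weights are also perturbed. It fails, on an open set of endowments, if concavity is weakened to quasiconcavity.
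\end{abstract}

\section{Introduction}

Consider an economy with $\ell$ goods, $m\ge1$ consumers and $J\ge0$ firms. Consumer $i$ has a utility function $u_i$, an endowment $e_i\in\R^\ell$ and a share $\theta_{ij}$ of firm $j$, whose production set is $Y_j\subseteq\R^\ell$. The competitive equilibrium problem is
\begin{equation}\tag{{\bf Eq}}\label{Eq}
\text{find $(p,x,y)$ with $\|p\|=1$ and}\quad
\begin{cases}
y_j\in\argmax\{\ip{p}{y'}: y'\in Y_j\}&\forall\, j,\\
x_i\in\argmax\{u_i(x'):\ip{p}{x'}\le I_i\}&\forall\, i,\\
\sum_i x_i=\sum_i e_i+\sum_j y_j,
\end{cases}
\end{equation}
where $I_i:=\ip{p}{e_i}+\sum_j\theta_{ij}\ip{p}{y_j}$ is the income of consumer $i$. The \emph{outcome} of an equilibrium is the pair $(p,t)$ with $t_i=u_i(x_i)$. We write $\cO(e)$ for the set of equilibrium outcomes at $e=(e_1,\dots,e_m)$.

Convexity is enough for \eqref{Eq} to have a solution. Using the model requires more. Comparative statics makes sense only if the outcomes are isolated and respond in a controlled way to the data. An approximate solution is informative only if it lies near an exact one. Debreu \cite{Debreu} showed that an exchange economy with $C^1$ demand functions has finitely many equilibria for all endowments outside a closed null set. This property is called \emph{generic determinacy}.

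Smoothness is much stronger than what existence needs. It fails for perfect complements, perfect substitutes, binding consumption constraints and the kinks produced by ambiguity aversion. Over the years it has been replaced by various weaker hypotheses, and these leave a basic question.
\begin{quote}
Does generic determinacy hold for all concave utility functions? If so, how close is an approximate equilibrium to an exact one?
\end{quote}
We answer the first question affirmatively, and show that the distance in the second is generically of the order of the square root of the residual.

The approach has a parallel in conic optimization. Wang, Louren\c{c}o and Pong \cite{WLP} study three-dimensional perspective cones. They describe the exposed faces through the conjugate function, show that the badly behaved exposing vectors form a null set, and deduce a generic error bound with exponent $1/2$. Similar objects appear here. A price and a welfare weight together expose a face of the perspective cone of a utility function, and an equilibrium is a compatible family of such faces.

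\subsection{Related works}

Oddness in the smooth case is due to Dierker \cite{Dierker}. Balasko \cite{Balasko} recast the theory in terms of the projection of an equilibrium manifold onto the endowments. For smooth and activity-analysis production, see \cite{Kehoe,MasColell}.

Rader \cite{Rader} replaced $C^1$ demand by demand that is differentiable almost everywhere and maps null sets to null sets. Shannon \cite{Shannon} developed regularity and degree theory for nonsmooth equations. Both use Sard-type theorems outside the smooth setting, as we do. Blume and Zame \cite{BlumeZame} proved generic determinacy for preferences definable in an o-minimal structure.

The closest works start from concave utilities. P\'ascoa and Werlang \cite{PW} obtain generic local uniqueness of prices under a nondegeneracy condition on the bordered Hessian, which exists almost everywhere by Alexandrov's theorem. Shannon and Zame \cite{SZ} allow infinitely many goods and assume \emph{quadratic concavity}, a curvature condition that makes the planner's allocation a Lipschitz function of the welfare weights. Rigotti and Shannon \cite{RS} treat the kinks arising in models of ambiguity. To the best of our knowledge, no earlier theorem covers all concave utilities, even for exchange economies with finitely many goods.

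The obstacle is that, for general concave utilities, neither demand as a function of prices nor the allocation as a function of welfare weights need be Lipschitz or single-valued. We use neither map. We combine the welfare weights of Negishi \cite{Negishi} with the parametrization of Minty \cite{Minty}, applied to one convex set that records total resources and all the utility levels. The individual bundles are then eliminated by conjugate functions. Using Minty's parametrization to obtain almost everywhere statements goes back to Mignot \cite{Mignot}; see also \cite{AA}. Qualitative results saying that approximate solutions are near exact ones appear in \cite{Anderson}.

\subsection{Main results}

Under Assumption~\ref{assu}, which imposes no differentiability, strict concavity or monotonicity, we prove the following.
\begin{itemize}
\item For almost every $e$, the set $\cO(e)$ is finite and has an odd number of elements. Each of them persists under perturbations of $e$ and has a first-order expansion; see Theorem~\ref{thm-det}.
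\item The number of outcomes is locally integrable in $e$. Its integral depends on the utilities only through the logarithm of the range of each marginal utility of income; see Theorem~\ref{thm-count}.
\item For almost every $e$, the outcome of every $\epsilon$-equilibrium is within $O(\sqrt\epsilon)$ of $\cO(e)$; see Theorem~\ref{thm-eb}.
\end{itemize}
Theorem~\ref{thm-inf} gives generic finiteness in arbitrary ordered commodity spaces without quadratic concavity. Unlike \cite{SZ}, it also perturbs the population weights.

Two features of the smooth theory are lost. The exceptional set need not be closed, and the total endowment must be allowed to vary. Example~\ref{ex-lost} shows that both losses are unavoidable.

Section~\ref{sec-pre} collects tools and assumptions. Section~\ref{sec-face} turns \eqref{Eq} into a square system of locally Lipschitz equations. Section~\ref{sec-measure} proves the determinacy and counting results, and Section~\ref{sec-eb} proves the error bound. Section~\ref{sec-inf} deals with infinitely many goods. Section~\ref{sec-final} shows that concavity cannot be relaxed and lists some questions.

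\section{Preliminaries}\label{sec-pre}

Norms are Euclidean, $B(R)$ is the closed ball of radius $R$ centered at the origin, and ${\rm d}(\cdot,S)$ is the distance to $S$. Null sets are Lebesgue null sets. Superscripts denote the coordinates of vectors in $\R^\ell$. For $\lambda\in\R^m$ we write $\bar\lambda:=\frac1m\sum_i\lambda_i$.

\subsection{Convex geometry, Lipschitz maps and degree}

Let $A$ be a nonempty closed convex set, with support function $\sigma_A$, normal cones $\cN_A(a)$ and projection $\PA$. The map $\PA$ is nonexpansive, and for $a\in A$ we have $\PA(a+n)=a$ if and only if $n\in\cN_A(a)$. Thus $z\mapsto(\PA(z),z-\PA(z))$ is a Lipschitz parametrization of all pairs of a point and a normal vector. The exponent $1/2$ will come from the following form of the Br{\o}ndsted--Rockafellar lemma \cite{BR}.

\begin{lemma}\label{lem-half}
If $a\in A$ and $\sigma_A(n)-\ip{n}{a}\le\delta$, then $\|\PA(a+n)-a\|\le\sqrt\delta$.
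\end{lemma}
\begin{proof}
Let $a'=\PA(a+n)$. Then $\ip{a+n-a'}{a-a'}\le0$, so $\|a-a'\|^2\le\ip{n}{a'-a}\le\delta$.
\end{proof}

\begin{fact}[Rademacher's theorem and the area formula {\cite[Chapter~3]{EG}}]\label{fact-area}
Let $U\subseteq\R^d$ be open and let $\Psi:U\to\R^d$ be locally Lipschitz. Then $\Psi$ is differentiable almost everywhere, and for every measurable $S\subseteq U$,
\[
\int_S|\det D\Psi|=\int_{\R^d}\#\big(S\cap\Psi^{-1}(v)\big)\,dv .
\]
In particular, $\Psi(S)$ is null if $S$ is null or if $\det D\Psi=0$ on $S$.
\end{fact}

\begin{fact}[Brouwer degree {\cite[Chapter~1]{Deimling}}]\label{fact-deg}
Let $U\subset\R^d$ be open and bounded, and let $G:{\rm cl}\,U\to\R^d$ be continuous with no zero on the boundary of $U$. The integer $\deg(G,U,0)$ is invariant under homotopies with no zero on the boundary, and it is nonzero only if $G$ has a zero. If $G$ has finitely many zeros, it is the sum of their local degrees. A zero $z$ at which $G$ is differentiable with invertible derivative is isolated and has local degree ${\rm sign}\det DG(z)$.
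\end{fact}

\subsection{Concave economies}

The following assumption is in force except in Section~\ref{sec-inf} and Example~\ref{ex-quasi}.

\begin{assumption}\label{assu}
\begin{enumerate}[\rm (i)]
\item Each $u_i:\R^\ell\to\R\cup\{-\infty\}$ is concave and upper semicontinuous, and does not attain its supremum. The set $X_i:=\{x:u_i(x)>-\infty\}$ lies in $\R^\ell_+$ and has nonempty interior.
\item Each $Y_j$ is closed and convex and contains $0$. The shares satisfy $\theta_{ij}\ge0$ and $\sum_i\theta_{ij}=1$.
\item If $v_j$ is a recession direction of $Y_j$ for each $j$ and $\sum_jv_j\in\R^\ell_+$, then every $v_j$ is zero.
\end{enumerate}
\end{assumption}
Endowments range over the open set $\Omega:=\prod_i{\rm int}\,X_i$.

\begin{remark}[Scope of Assumption~\ref{assu}]
Item {\rm (iii)} only keeps the attainable allocations bounded, and it is void in an exchange economy. Free disposal is modeled by a firm with $Y_j=-\R^\ell_+$. Item {\rm (i)} admits linear, Leontief, logarithmic and piecewise linear utilities, maxmin expected utility with any increasing concave index, and functions with a dense set of kinks. In ordinal terms, we require preferences to be concavifiable \cite{Kannai}.
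\end{remark}

We count outcomes because allocations can be indeterminate for trivial reasons, as when two consumers have the same linear utility. If the $u_i$ are strictly quasiconcave, then $p$ determines $x$, so our results also count the pairs $(p,x)$.

\subsection{Error bounds}

\begin{definition}
Let $\epsilon\ge0$. A triple $(p,x,y)$ with $\|p\|=1$, $x_i\in X_i$ and $y_j\in Y_j$ is an \emph{$\epsilon$-equilibrium} at $e$ if $\|\sum_ix_i-\sum_jy_j-\sum_ie_i\|\le\epsilon$ and, for all $i$ and $j$,
\[
\ip{p}{y_j}\ge\sigma_{Y_j}(p)-\epsilon,\qquad \ip{p}{x_i}\le I_i+\epsilon,\qquad u_i(x_i)\ge V_i-\epsilon,
\]
where $V_i:=\sup\{u_i(x'):\ip{p}{x'}\le I_i\}$. A \emph{multiplier} for consumer $i$ is a number $\mu_i\ge0$ such that
\begin{equation}\label{eq-mult}
u_i(x')\le V_i+\mu_i(\ip{p}{x'}-I_i)\qquad\forall\,x'\in\R^\ell .
\end{equation}
\end{definition}
The $0$-equilibria are the solutions of \eqref{Eq}, and $\mu_i$ is a marginal utility of income.

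\section{Facial structure of the equilibrium problem}\label{sec-face}

\subsection{Exposed faces and a Lipschitz system}\label{sec-system}

In this subsection, $K_1,\dots,K_m\subset\R^\ell\times\R$ and $\hat Y_1,\dots,\hat Y_J\subset\R^\ell$ are arbitrary nonempty compact convex sets. Later they will be truncations of the hypographs of the $u_i$ and of the $Y_j$. Define the Lipschitz functions
\begin{equation}\label{eq-h}
h_i(p,\lambda_i):=\max_{(x_i,t_i)\in K_i}\{\lambda_it_i-\ip{p}{x_i}\},\qquad
\pi_j(p):=\max_{y_j\in\hat Y_j}\ip{p}{y_j}.
\end{equation}
The vector $(p,-\lambda_i,h_i(p,\lambda_i))$ exposes the face of the cone generated by $K_i\times\{1\}$ that corresponds to the maximizers in \eqref{eq-h}. When $K_i$ is a truncated hypograph, this is a truncated perspective cone, and for $\lambda_i>0$ the function $h_i$ is the perspective of a conjugate function, as in \cite[Section~3]{WLP}.

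We aggregate these sets into the compact convex set
\[
A:=\Big\{\Big(\sum_ix_i-\sum_jy_j,\ t_1,\dots,t_m\Big):(x_i,t_i)\in K_i,\ y_j\in\hat Y_j\Big\}\subset\R^\ell\times\R^m .
\]
A choice of points $(x_i,t_i)$ and $y_j$ producing $a\in A$ is called a \emph{decomposition} of $a$. For $z\in\R^{\ell+m}$, write
\[
(\omega(z),t(z)):=\PA(z),\qquad(-p(z),\lambda(z)):=z-\PA(z),
\]
and set
\begin{equation}\label{eq-w}
w_i(z):=\lambda_i(z)t_i(z)-h_i(p(z),\lambda_i(z))-\sum_j\theta_{ij}\pi_j(p(z)).
\end{equation}
All these functions are locally Lipschitz. Decompositions may be nonunique and may vary wildly with $z$. The next lemma shows that $w_i$ nevertheless gives the value of each consumer's bundle net of dividends.

\begin{lemma}\label{lem-face}
Let $a\in A$, fix a decomposition of $a$, and let $z=a+(-p,\lambda)$. Then $\PA(z)=a$ if and only if all the points of the decomposition attain the maxima in \eqref{eq-h}. In that case,
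\begin{equation}\label{eq-walras}
w_i(z)=\ip{p}{x_i}-\sum_j\theta_{ij}\ip{p}{y_j}\quad\forall\,i,\qquad\sum_iw_i(z)=\ip{p(z)}{\omega(z)}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\sigma_A(-p,\lambda)=\sum_ih_i(p,\lambda_i)+\sum_j\pi_j(p)$. Hence
\begin{equation}\label{eq-gap}
\sigma_A(-p,\lambda)-\ip{(-p,\lambda)}{a}=\sum_i\big[h_i(p,\lambda_i)-\lambda_it_i+\ip{p}{x_i}\big]+\sum_j\big[\pi_j(p)-\ip{p}{y_j}\big].
\end{equation}
Every bracket is nonnegative, and the left side vanishes exactly when $\PA(z)=a$. This proves the equivalence. Substituting in \eqref{eq-w} and summing over $i$ gives \eqref{eq-walras}.
\end{proof}

For $\rho\in\R$ and $e\in\R^{\ell m}$, define a map of $\R^{\ell+m}$ into itself by
\[
F(z;\rho,e):=\Big(\omega(z)-\sum_ie_i,\ \big(w_i(z)-\ip{p(z)}{e_i}+\bar\lambda(z)-\rho\big)_{i=1}^m\Big).
\]
The second identity in \eqref{eq-walras} holds for every $z$. Summing the last $m$ components therefore shows that
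\begin{equation}\label{eq-zero}
F(z;\rho,e)=0\iff\omega(z)=\sum_ie_i,\quad\bar\lambda(z)=\rho,\quad w_i(z)=\ip{p(z)}{e_i}\ \ \forall\,i .
\end{equation}

\subsection{Equilibria as zeros}\label{sec-zeros}

Fix a nonempty compact set $Q\subset\Omega$. We choose the following constants.
\begin{itemize}
\item Take $r\in(0,1]$ with $e_i+B(r)\subset{\rm int}\,X_i$ for all $e\in Q$ and all $i$. Take $b_i\in\R$ with $u_i\ge b_i+1$ on all these balls.
\item Take $M$ such that $\|e_i\|\le M-1$ on $Q$, and such that $\|x_i\|,\|y_j\|\le M$ whenever $x_i\in\R^\ell_+$, $y_j\in Y_j$, $e\in Q$ and $\|\sum_ix_i-\sum_jy_j-\sum_ie_i\|\le1$. Such an $M$ exists, since normalizing an unbounded sequence of these allocations would contradict Assumption~\ref{assu}(iii).
\item Let $\bar u_i:=\max_{B(M)}u_i$. Since $u_i$ does not attain its supremum, there are points $\tilde x_i$ and a number $\gamma>0$ with $u_i(\tilde x_i)\ge\bar u_i+\gamma$. Put $M':=\max_i\|\tilde x_i\|$, so that $M'>M$.
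\end{itemize}
We apply Section~\ref{sec-system} to
\begin{equation}\label{eq-trunc}
K_i:=\{(x_i,t_i):\|x_i\|\le M',\ b_i\le t_i\le u_i(x_i)\},\qquad\hat Y_j:=Y_j\cap B(M').
\end{equation}
In this subsection, $c$ and $C$ are positive constants that depend only on the economy and on the choices above.

\begin{lemma}\label{lem-apriori}
Let $e\in Q$ and $\rho\in[1,2]$. Suppose that $\lambda(z)\ge0$, $\bar\lambda(z)=\rho$ and $\omega(z)=\sum_ie_i$. Then $p(z)\ne0$ and $\|z\|\le C$. If $\lambda_i(z)=0$, then $w_i(z)<\ip{p(z)}{e_i}$.
\end{lemma}
\begin{proof}
Write $p=p(z)$ and $\lambda=\lambda(z)$, and decompose $\PA(z)$. Then $\|x_i\|\le M$, so $t_i\le\bar u_i$. By Lemma~\ref{lem-face}, $(x_i,t_i)$ maximizes in \eqref{eq-h}. Comparing it with $(\tilde x_i,u_i(\tilde x_i))\in K_i$ gives $\ip{p}{\tilde x_i-x_i}\ge\lambda_i\gamma$. Some $\lambda_i$ is positive, so $p\neq0$.

Next compare $(x_i,t_i)$ with $(e_i-rp/\|p\|,b_i)\in K_i$. Since $\pi_j(p)\ge0$, we get
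\[
w_i(z)-\ip{p}{e_i}\le\ip{p}{x_i-e_i}\le-r\|p\|+\lambda_i(\bar u_i-b_i).
\]
This proves the last claim. The left sides add up to zero by \eqref{eq-walras}, so $\|p\|\le C$. Since $A$ is bounded and $0\le\lambda_i\le2m$, it follows that $\|z\|\le C$.
\end{proof}

\begin{lemma}\label{lem-mult}
Let $e\in Q$ and $0\le\epsilon\le\epsilon_0:=\min\{\gamma/2,\,r/(2J+2)\}$. Let $(p,x,y)$ be an $\epsilon$-equilibrium at $e$, and put $t_i=u_i(x_i)$. Then $(x_i,t_i)\in K_i$ and $y_j\in\hat Y_j$. Multipliers exist, and every multiplier lies in $[c,C]$. With $\lambda_i:=1/\mu_i$,
\begin{equation}\label{eq-approx}
|\ip{p}{x_i}-I_i|\le C\epsilon,\qquad h_i(p,\lambda_i)\le\lambda_it_i-\ip{p}{x_i}+C\epsilon,\qquad\pi_j(p)\le\ip{p}{y_j}+\epsilon .
\end{equation}
\end{lemma}
\begin{proof}
We have $\|x_i\|,\|y_j\|\le M$, so $V_i\le t_i+\epsilon\le\bar u_i+\epsilon$. Since $0\in Y_j$, we have $\ip{p}{y_j}\ge-\epsilon$ and hence $I_i\ge\ip{p}{e_i}-r/2$. The point $e_i-rp\in{\rm int}\,X_i$ thus costs at most $I_i-r/2$. It follows that $V_i\ge b_i+1$ and $t_i\ge b_i$, so $(x_i,t_i)\in K_i$. Slater's condition also holds, so a multiplier exists \cite[Theorem~28.2]{Rock}.

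We use \eqref{eq-mult} at three points. At $e_i-rp$ it gives $\mu_ir/2\le\bar u_i-b_i$. At $\tilde x_i$ it gives $\gamma/2\le\mu_i(M'+M)$. At $x_i$ it gives $I_i-\ip{p}{x_i}\le\epsilon/\mu_i$. This proves the bounds on $\mu_i$ and the first inequality in \eqref{eq-approx}. By \eqref{eq-mult} we also have $h_i(p,\lambda_i)\le\lambda_iV_i-I_i$, which yields the second inequality. The third follows from $\hat Y_j\subseteq Y_j$.
\end{proof}

Define
\[
Z(\rho,e):=\{z:\lambda(z)\ge0,\ F(z;\rho,e)=0\},\qquad\phi(z):=\big(p(z)/\|p(z)\|,\ t(z)\big).
\]

\begin{proposition}\label{prop-zero}
Let $e\in Q$ and $\rho\in[1,2]$. The set $Z(\rho,e)$ is compact, and at each of its points $p(z)\ne0$ and all $\lambda_i(z)>0$. The map $\phi$ sends $Z(\rho,e)$ onto $\cO(e)$, and its fibers in $Z(\rho,e)$ are convex.
\end{proposition}
\begin{proof}
The first assertions follow from \eqref{eq-zero} and Lemma~\ref{lem-apriori}.

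Let $z\in Z(\rho,e)$, write $p=p(z)$, and decompose $\PA(z)$. Markets clear, so $\|x_i\|,\|y_j\|\le M<M'$. By Lemma~\ref{lem-face}, $y_j$ is a local, and hence global, maximizer of profit on $Y_j$. Since $\lambda_i(z)>0$, we have $t_i=u_i(x_i)$. By \eqref{eq-walras} and \eqref{eq-zero}, $x_i$ costs exactly the income of consumer $i$. Suppose an affordable $x'$ had $u_i(x')>t_i$. Then points $x''\ne x_i$ of the segment $[x_i,x']$ close to $x_i$ would be affordable and better than $x_i$, with $(x'',u_i(x''))\in K_i$. This contradicts maximality in \eqref{eq-h}. So $(p/\|p\|,x,y)$ is an equilibrium with outcome $\phi(z)$.

Conversely, let $(\hat p,x,y)$ be an equilibrium with outcome $(\hat p,t)$. By Lemma~\ref{lem-mult} with $\epsilon=0$, all budget constraints are binding, and the points $(x_i,t_i)$ and $y_j$ form a decomposition of $a:=(\sum_ie_i,t)\in A$. Consider the convex set
\[
S:=\{(-p,\lambda)\in\cN_A(a):p\in\R_+\hat p,\ \lambda\ge0,\ \bar\lambda=\rho\}.
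\]
By Lemmas~\ref{lem-mult} and~\ref{lem-face}, it contains a positive multiple of $(-\hat p,1/\mu_1,\dots,1/\mu_m)$. For $n\in S$, the identity \eqref{eq-walras} and the binding budget constraints give $a+n\in Z(\rho,e)$, and then $\phi(a+n)=(\hat p,t)$. Every point of the fiber over $(\hat p,t)$ has this form. So the fiber is the nonempty convex set $a+S$.
\end{proof}

\begin{proposition}\label{prop-deg}
Let $e\in Q$ and $\rho\in[1,2]$, and let $U:=\{z:\|z\|<R,\ \lambda_i(z)>0\ \forall\,i\}$, where $R$ exceeds the bound in Lemma~\ref{lem-apriori}. Then $\deg(F(\cdot;\rho,e),U,0)=1$. In particular, $\cO(e)\neq\emptyset$.
\end{proposition}
\begin{proof}
For $s\in[0,1]$, let
\[
H_s:=\Big(\omega-\sum_ie_i,\ \big(s(w_i-\ip{p}{e_i})+(1-s)(\lambda_i-\bar\lambda)+\bar\lambda-\rho\big)_{i=1}^m\Big),
\]
so that $H_1=F(\cdot;\rho,e)$. Suppose that $H_s(z)=0$ with $z\in{\rm cl}\,U$. Summing the last $m$ components gives $\bar\lambda=\rho$, and so
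\[
s(w_i-\ip{p}{e_i})+(1-s)(\lambda_i-\rho)=0\qquad\forall\,i .
\]
By Lemma~\ref{lem-apriori}, $\|z\|<R$, and the left side would be negative if $\lambda_i=0$. Thus $z\in U$, and $H_0$ and $H_1$ have the same degree on $U$.

The map $H_0=(\omega-\sum_ie_i,\ (\lambda_i-\rho)_i)$ is monotone. Indeed, if $\Delta$ denotes the increment between two points, then
\[
\ip{\Delta H_0}{\Delta z}=\|\Delta\omega\|^2+\|\Delta\lambda\|^2+\ip{\Delta(\omega,t)}{\Delta(-p,\lambda)}\ge0,
\]
because the normal cone mapping is monotone.

It also has a zero. Let $a$ maximize $\rho\sum_it_i$ over the points $(\omega,t)\in A$ with $\omega=\sum_ie_i$. The vector $\sum_ie_i$ is interior to the image of $A$ in $\R^\ell$, so there is a Lagrange multiplier $p$ with $n:=(-p,\rho,\dots,\rho)\in\cN_A(a)$. Then $z_0:=a+n$ is a zero of $H_0$, and $z_0\in U$ by Lemma~\ref{lem-apriori}. By monotonicity, $(1-s)H_0(z)+s(z-z_0)$ vanishes only at $z_0$ when $s\in(0,1]$. Hence the degree is that of $z\mapsto z-z_0$, which is $1$.
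\end{proof}

\section{Measure zero for the critical economies}\label{sec-measure}

For the next proposition, the sets $K_i$ and $\hat Y_j$ are again arbitrary, as in Section~\ref{sec-system}. We call $(\rho,e)$ \emph{regular} if, at every zero $z$ of $F(\cdot;\rho,e)$ with $p(z)\neq0$, the maps $\PA,w_1,\dots,w_m$ are differentiable and $D_zF(z;\rho,e)$ is invertible.

\begin{proposition}\label{prop-sard}
\begin{enumerate}[\rm (i)]
\item Almost every $(\rho,e)\in\R\times\R^{\ell m}$ is regular.
\item If all the $K_i$ and $\hat Y_j$ lie in balls $B(R)$, then
\[
\int_{[1,2]\times B(R)}\#\{z\in B(R):\|p(z)\|\ge1,\ F(z;\rho,e)=0\}\,d(\rho,e)\le C,
\]
where $C$ depends only on $\ell$, $m$, $J$ and $R$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a good $g\in\{1,\dots,\ell\}$. Let $\hat e$ collect the coordinates $e_i^{g'}$ with $i\ge2$ and $g'\neq g$. The set $U_g:=\{(z,\hat e):p^g(z)\ne0\}$ is open in a space of dimension
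\[
\ell+m+(\ell-1)(m-1)=\ell m+1 .
\]
By \eqref{eq-zero} and \eqref{eq-walras}, each $(z,\hat e)\in U_g$ determines exactly one $(\rho,e)$ that has the prescribed coordinates $\hat e$ and satisfies $F(z;\rho,e)=0$. It is given by
\begin{equation}\label{eq-psi}
\rho=\bar\lambda(z),\qquad e_i^g=\frac{w_i(z)-\sum_{g'\ne g}p^{g'}(z)e_i^{g'}}{p^g(z)}\quad(i\ge2),\qquad e_1=\omega(z)-\sum_{i\ge2}e_i .
\end{equation}
This defines a locally Lipschitz map $\Psi_g:U_g\to\R^{\ell m+1}$ between spaces of equal dimension.

(i) Let $T$ be the null set where one of $\PA,w_1,\dots,w_m$ is not differentiable. Then $\Psi_g$ is differentiable whenever $z\notin T$. By Fact~\ref{fact-area}, the set
\[
\Sigma:=\bigcup_g\Psi_g\big(\{(z,\hat e)\in U_g:z\in T\text{ or }\det D\Psi_g(z,\hat e)=0\}\big)
\]
is null. Let $(\rho,e)\notin\Sigma$, and let $z$ be a zero with $p^g(z)\ne0$ for some $g$. Then $\Psi_g(z,\hat e)=(\rho,e)$, so $z\notin T$ and $D\Psi_g(z,\hat e)$ is invertible.

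Suppose that $D_zF\,\zeta=0$, and denote derivatives in the direction $\zeta$ by dots. Then $\dot\omega=0$ and $\dot w_i-\ip{\dot p}{e_i}+\dot{\bar\lambda}=0$ for all $i$. Differentiating $\sum_iw_i=\ip{p}{\omega}$ gives $\sum_i\dot w_i=\sum_i\ip{\dot p}{e_i}$. Hence $\dot{\bar\lambda}=0$ and $\dot w_i=\ip{\dot p}{e_i}$. By \eqref{eq-psi}, $D\Psi_g(z,\hat e)$ annihilates $(\zeta,0)$. Thus $\zeta=0$.

(ii) Each zero being counted gives a preimage of $(\rho,e)$ under some $\Psi_g$ in the compact set
\[
S_g:=\{(z,\hat e):\|z\|\le R,\ \|\hat e\|\le R,\ |p^g(z)|\ge\ell^{-1/2}\}.
\]
The projection $\PA$ is nonexpansive, and the functions in \eqref{eq-h} are $R$-Lipschitz and vanish at the origin. So \eqref{eq-w} and \eqref{eq-psi} bound $\|D\Psi_g\|$ almost everywhere on $S_g$ in terms of $\ell,m,J,R$. Now apply Fact~\ref{fact-area} and sum over $g$.
\end{proof}

We return to the sets \eqref{eq-trunc}. Call $e\in\Omega$ a \emph{regular economy} if there are a compact $Q\subset\Omega$ with $e\in{\rm int}\,Q$ and a $\rho\in[1,2]$ such that $(\rho,e)$ is regular for the system built in Section~\ref{sec-zeros}. The interiors of countably many sets $Q$ cover $\Omega$. By Proposition~\ref{prop-sard}(i) and Fubini's theorem, almost every $e\in\Omega$ is a regular economy.

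\begin{lemma}\label{lem-lin}
Let $e$ be a regular economy, with associated $Q$ and $\rho$. Then $Z(\rho,e)$ is finite, and for every $R>0$ there is a constant $C$ such that
\begin{equation}\label{eq-lin}
{\rm d}(z,Z(\rho,e))\le C\|F(z;\rho,e)\|\qquad\text{whenever }\|z\|\le R\text{ and }\lambda(z)\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
The set $Z(\rho,e)$ is nonempty and compact by Propositions~\ref{prop-zero} and~\ref{prop-deg}. At each of its points, $F(\cdot;\rho,e)$ has an invertible derivative. So these points are isolated, and \eqref{eq-lin} holds in an open neighborhood of them. On the rest of the compact set $\{z\in B(R):\lambda(z)\ge0\}$, the function $\|F(\cdot;\rho,e)\|$ is bounded away from zero.
\end{proof}

\begin{theorem}[generic determinacy]\label{thm-det}
For every regular economy $e$, and hence for almost every $e\in\Omega$, the following statements hold.
\begin{enumerate}[\rm (i)]
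\item The set $\cO(e)$ is finite and has an odd number of elements $\phi_1,\dots,\phi_N$.
\item There are linear maps $D_1,\dots,D_N$ such that, as $e'\to e$, the Hausdorff distance between $\cO(e')$ and $\{\phi_k+D_k(e'-e):1\le k\le N\}$ is $o(\|e'-e\|)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Write $Z(\rho,e)=\{z_1,\dots,z_N\}$. A nonempty finite convex set is a point, so by Proposition~\ref{prop-zero} the map $\phi$ is a bijection from $Z(\rho,e)$ onto $\cO(e)$. By Fact~\ref{fact-deg} and Proposition~\ref{prop-deg},
\[
\sum_{k=1}^N{\rm sign}\det D_zF(z_k;\rho,e)=1 .
\]
Hence $N$ is odd.

(ii) Let $e'\in Q$ be close to $e$, and let $z\in Z(\rho,e')$. By Lemma~\ref{lem-apriori}, $z$ is bounded uniformly in $e'$, so $\|F(z;\rho,e)\|=O(\|e'-e\|)$. By \eqref{eq-lin}, $\|z-z_k\|=O(\|e'-e\|)$ for some $k$. The map $F$ is jointly differentiable in its first and last arguments at $(z_k,e)$. Expanding the equation $F(z;\rho,e')=0$ gives
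\[
z=z_k-(D_zF)^{-1}D_eF\,(e'-e)+o(\|e'-e\|),
\]
with the derivatives taken at $(z_k;\rho,e)$.

Conversely, each $z_k$ has local degree $\pm1$, and all $\lambda_i$ are positive near it. So a fixed small ball around $z_k$ meets $Z(\rho,e')$ for all $e'$ near $e$. Finally, $\phi$ is differentiable at $z_k$ and maps $Z(\rho,e')$ onto $\cO(e')$. The claim follows with $D_k:=-D\phi(z_k)(D_zF)^{-1}D_eF$.
\end{proof}

\subsection{The expected number of equilibria}

Fix a nonempty compact set $Q\subset\Omega$, and let $M$ be as in Section~\ref{sec-zeros}. Let $\mu_i^-$ and $\mu_i^+$ be the infimum and the supremum of the multipliers of consumer $i$ over all equilibria with $e\in Q$. By Lemma~\ref{lem-mult}, the ratio $\kappa_i:=\mu_i^+/\mu_i^-$ is finite. It is unchanged by positive affine transformations of $u_i$.

\begin{theorem}\label{thm-count}
There is a constant $C$, depending only on $\ell$, $m$, $J$ and $M$, such that
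\[
\int_Q\#\cO(e)\,de\le C\prod_{i=1}^m(1+\log_2\kappa_i),
\]
where the integral is understood as an upper integral.
\end{theorem}
\begin{proof}
Choose integers $0\le k_i\le\log_2\kappa_i$ and put $d_i:=2^{k_i}\mu_i^-$. Consider the class of equilibria with $e\in Q$ that have multipliers $\mu_i\in[d_i,2d_i)$ for all $i$. There are at most $\prod_i(1+\log_2\kappa_i)$ classes, and they cover all the equilibria. It suffices to bound the contribution of one nonempty class.

For two equilibria in the class, with bundles $x_i$ and $x_i'$, the inequality \eqref{eq-mult} gives
\[
u_i(x_i')-u_i(x_i)\le\mu_i\ip{p}{x_i'-x_i}\le4Md_i .
\]
Let $c_i$ be the utility of consumer $i$ in one fixed member of the class, and set $\tilde u_i:=(u_i-c_i)/d_i$. Then $|\tilde u_i(x_i)|\le4M$ throughout the class. Apply Section~\ref{sec-system} to
\[
\tilde K_i:=\{(x_i,t_i):\|x_i\|\le M,\ |t_i|\le4M,\ t_i\le\tilde u_i(x_i)\},\qquad\tilde Y_j:=Y_j\cap B(M),
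\]
and let $\tilde F$ be the resulting map.

Take an equilibrium $(p,x,y)$ at $e$ in the class, and let $\lambda_i:=d_i/\mu_i\in(1/2,1]$. By \eqref{eq-mult}, the points $(x_i,\tilde u_i(x_i))$ and $y_j$ attain the maxima in \eqref{eq-h} for these sets. Given $\rho\in[1,2]$, put $s:=\rho/\bar\lambda\in[1,4]$ and
\[
z:=\Big(\sum_ie_i,\ \tilde u_1(x_1),\dots,\tilde u_m(x_m)\Big)+s(-p,\lambda).
\]
By Lemma~\ref{lem-face} and \eqref{eq-zero}, $\tilde F(z;\rho,e)=0$ and $\|p(z)\|=s\ge1$. The norms of $z$ and $e$ are bounded in terms of $m$ and $M$, and $z$ determines the outcome. So, for every $\rho\in[1,2]$, the number of outcomes at $e$ coming from the class is at most the integrand in Proposition~\ref{prop-sard}(ii), for some $R$ depending only on $m$ and $M$. Integrating over $\rho$ and $e$ finishes the proof.
\end{proof}

In particular, if the endowments are drawn from a bounded density on $Q$, the expected number of outcomes is finite. The bound involves no curvature constant and no count of the pieces of the utilities or technologies.

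\section{Almost everywhere H\"olderian error bounds}\label{sec-eb}

\begin{theorem}[error bound with exponent $1/2$]\label{thm-eb}
For every regular economy $e$, and hence for almost every $e\in\Omega$, there are $C,\epsilon_1>0$ such that every $\epsilon$-equilibrium $(p,x,y)$ at $e$ with $\epsilon\le\epsilon_1$ satisfies
\[
{\rm d}\big((p,u_1(x_1),\dots,u_m(x_m)),\ \cO(e)\big)\le C\sqrt\epsilon .
\]
\end{theorem}
\begin{proof}
Let $Q$ and $\rho$ be associated with $e$. The constants implicit below do not depend on $\epsilon$ or on the $\epsilon$-equilibrium. Take $t_i$ and $\lambda_i$ from Lemma~\ref{lem-mult}, and set
\[
s:=\rho/\bar\lambda,\qquad a:=\Big(\sum_ix_i-\sum_jy_j,\ t\Big)\in A,\qquad n:=s(-p,\lambda),\qquad z:=a+n .
\]
The numbers $s$ and $\lambda_i$ are bounded above and bounded away from zero. By \eqref{eq-gap} and \eqref{eq-approx}, $\sigma_A(n)-\ip{n}{a}=O(\epsilon)$. Lemma~\ref{lem-half} then gives
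\begin{equation}\label{eq-close}
(\omega(z),t(z))=a+O(\sqrt\epsilon),\qquad(p(z),\lambda(z))=s(p,\lambda)+O(\sqrt\epsilon).
\end{equation}
In particular, $z$ is bounded, and $\lambda(z)\ge0$ when $\epsilon$ is small.

The right side of \eqref{eq-w} is a locally Lipschitz function of $(t,p,\lambda)$, and it is positively homogeneous in $(p,\lambda)$. Using \eqref{eq-close} and then \eqref{eq-approx}, we get
\begin{align*}
w_i(z)&=s\Big(\lambda_it_i-h_i(p,\lambda_i)-\sum_j\theta_{ij}\pi_j(p)\Big)+O(\sqrt\epsilon)\\
&=s\Big(\ip{p}{x_i}-\sum_j\theta_{ij}\ip{p}{y_j}\Big)+O(\sqrt\epsilon)=\ip{p(z)}{e_i}+O(\sqrt\epsilon).
\end{align*}
Also $\omega(z)=\sum_ie_i+O(\sqrt\epsilon)$ and $\bar\lambda(z)=\rho+O(\sqrt\epsilon)$. Hence $\|F(z;\rho,e)\|=O(\sqrt\epsilon)$.

By Lemma~\ref{lem-lin}, some $z^*\in Z(\rho,e)$ satisfies $\|z-z^*\|=O(\sqrt\epsilon)$. Together with \eqref{eq-close} and the lower bound on $s$, this gives $\|(p,t)-\phi(z^*)\|=O(\sqrt\epsilon)$. Since $\phi(z^*)\in\cO(e)$, the proof is complete.
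\end{proof}

\begin{example}[the exponent is optimal]
Let $\ell=2$, $m=1$, $J=0$ and $u_1(x)=\log x^1+\log x^2$. At any $e\in\Omega$, the unique equilibrium price $p^*$ is proportional to $(1/e^1,1/e^2)$. For unit vectors $p$ near $p^*$, we have $V_1=2\log(\ip{p}{e}/2)-\log(p^1p^2)$. This smooth function of $p$ attains its minimum value $u_1(e)$ at $p^*$. So $(p,e)$ is an $\epsilon$-equilibrium with $\epsilon=O(\|p-p^*\|^2)$, and no exponent larger than $1/2$ is valid at any $e$.
\end{example}

\section{Infinitely many goods}\label{sec-inf}

The functions $h_i$ depend on the whole price vector, so the preceding argument needs finitely many goods. We can avoid them by working directly with the perspective cone, whose scaling variables are the population weights.

Let $L$ be an ordered real vector space with positive cone $L_+$. No topology is needed. Fix $\bar e_1,\dots,\bar e_m\in L_+$ and put $\xi:=\sum_i\bar e_i$. Let each $u_i:L_+\to\R$ be concave and nondecreasing, with $s\mapsto u_i(s\xi)$ strictly increasing on $[0,\infty)$.

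For $\nu,\tau\in(0,\infty)^m$, consider the exchange economy with a mass $\nu_i$ of consumers of type $i$, each endowed with $e_i:=\bar e_i+\tau_i\xi$. An equilibrium consists of a positive linear functional $p$ with $p(\xi)=1$ and bundles $x_i\in L_+$. Each $x_i$ must maximize $u_i$ subject to $p(x)\le p(e_i)$, and markets must clear: $\sum_i\nu_ix_i=\sum_i\nu_ie_i$.

\begin{theorem}\label{thm-inf}
For almost every $(\nu,\tau)\in(0,\infty)^{2m}$, only finitely many utility profiles $(u_i(x_i))_{i=1}^m$ occur in equilibrium.
\end{theorem}
\begin{proof}
It suffices to treat $(\nu,\tau)\in[1/R,R]^{2m}$ for a fixed $R\ge1$. Consider an equilibrium and put $t_i=u_i(x_i)$. Market clearing gives $x_i\le M\xi$ with $M:=mR^2(1+R)$, so $u_i(0)\le t_i\le u_i(M\xi)$.

The function $I\mapsto\sup\{u_i(x):x\in L_+,\ p(x)\le I\}$ is concave and nondecreasing on $[0,\infty)$. It is finite at the interior point $p(e_i)\ge1/R$, so it has a supergradient $\mu_i\ge0$ there. Thus
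\begin{equation}\label{eq-inf}
u_i(x)\le t_i+\mu_i\,(p(x)-p(e_i))\qquad\forall\,x\in L_+ .
\end{equation}
Taking $x=(M+1)\xi$ and $x=0$, we obtain
\[
0<\frac{u_i((M+1)\xi)-u_i(M\xi)}{M+1}\le\mu_i\le R\,\big(u_i(M\xi)-u_i(0)\big).
\]
Put $\lambda_i:=1/\mu_i$ and $\eta_i:=\lambda_it_i-\tau_i$.

Let $\mathcal C\subset\R^{2m+1}$ be the closure of the set of triples $(\nu',\beta',T')$ with $\nu'\in(0,\infty)^m$ for which there are $x_i'\in L_+$ satisfying
\[
\sum_i\nu_i'(x_i'-\bar e_i)=\beta'\xi,\qquad T_i'\le\nu_i'u_i(x_i')\quad\forall\,i .
\]
In the variables $(\nu_i',\nu_i'x_i')$, the first condition is linear and the second involves the concave perspective of $u_i$. So $\mathcal C$ is a closed convex cone, and it does not depend on $(\nu,\tau)$.

By \eqref{eq-inf}, $\lambda_iT_i'\le\nu_i'(\eta_i+p(x_i'-\bar e_i))$. Summing over $i$ gives
\[
\ip{\lambda}{T'}\le\ip{\eta}{\nu'}+\beta'\qquad\text{on }\mathcal C .
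\]
Equality holds at $a:=(\nu,\ip{\nu}{\tau},(\nu_it_i)_i)\in\mathcal C$. Hence, for $s\in[1,2]$, the point $z:=a+s(-\eta,-1,\lambda)$ projects onto $a$.

For a general $z\in\R^{2m+1}$, write ${\rm P}_{\mathcal C}(z)=(\nu,\beta,T)$ and $z-{\rm P}_{\mathcal C}(z)=(-H,-s,\Lambda)$. On the open set where $s>0$ and all $\nu_i>0$, define the locally Lipschitz map
\[
\Psi(z):=\Big(s,\ \nu,\ \big((\Lambda_iT_i/\nu_i-H_i)/s\big)_{i=1}^m\Big)\in\R^{2m+1}.
\]
The point built from an equilibrium satisfies $\Psi(z)=(s,\nu,\tau)$, and it determines $t_i=T_i/\nu_i$. By the bounds above, all such points lie in one compact subset $S$ of the domain of $\Psi$. By Fact~\ref{fact-area}, $S\cap\Psi^{-1}(s,\nu,\tau)$ is finite for almost every $(s,\nu,\tau)$. Fubini's theorem finishes the proof.
\end{proof}

\section{Final remarks and open questions}\label{sec-final}

We first show that the two losses mentioned in the introduction are unavoidable.

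\begin{example}\label{ex-lost}
Let $\ell=2$ and $J=0$.
\begin{enumerate}[\rm (i)]
\item Take one consumer with utility $\psi(x^1)+x^2$ on $\R^2_+$, where $\psi$ is continuous, increasing and concave, with a dense set of kinks. There is a continuum of equilibrium prices whenever $e^1$ is a kink. So the exceptional set can be dense.
\item Take two consumers with utility $\min\{x^1,x^2\}$ on $\R^2_+$. If the two goods have the same total supply, every positive unit vector is an equilibrium price, however the supply is distributed. So the total endowment cannot be held fixed.
\end{enumerate}
\end{example}

\subsection{Concavity cannot be relaxed}

Equilibria depend only on preferences, so one might expect convexity of preferences to suffice. The following Weierstrass-type construction shows that it does not, even for $C^1$ utilities.

\begin{example}\label{ex-quasi}
There is an exchange economy with two goods and two consumers, in which $u_1$ is $C^1$, strictly increasing and strictly quasiconcave and $u_2$ is linear, such that every endowment in a nonempty open set has infinitely many equilibrium prices.
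\end{example}
\begin{proof}
For $\alpha\ge0$ and $s\in\R$, let
\[
W(\alpha,s):=\sum_{k\ge1}2^{-k}4^{-k^2}\sin\big(4^{k^2}s+2^{k^2}\alpha\big),\qquad
\Gamma(\alpha,s):=s-\alpha+\exp(-\alpha)\Big(1+\frac{W(\alpha,s)}8\Big).
\]
The series for $W$, $W_s$, $W_\alpha$ and $W_{\alpha\alpha}$ converge uniformly and are bounded by $1$ in absolute value. Hence $\Gamma_s\ge7/8$, $-3<\Gamma_\alpha<-1$ and $\Gamma_{\alpha\alpha}>0$. For $(\alpha,\beta)\in\R^2_+$, let $u_1(\alpha,\beta)$ be the unique $s$ with $\Gamma(\alpha,s)=\beta$. Its indifference curves are the decreasing, strictly convex graphs of the functions $\Gamma(\cdot,s)$, so $u_1$ has the stated properties. Let $u_2(\alpha,\beta):=\beta$ on $\R^2_+$.

Take positive endowments $e_i=(\alpha_i,\beta_i)$ with $\beta_1>3\alpha_2$, and put $\alpha:=\alpha_1+\alpha_2$. Suppose that $s$ solves
\[
G(s):=\Gamma(\alpha,s)-\alpha_2\Gamma_\alpha(\alpha,s)=\beta_1,
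\]
and let $q:=-\Gamma_\alpha(\alpha,s)\in(1,3)$. The bundles
\[
x_1=(\alpha,\beta_1-q\alpha_2)=(\alpha,\Gamma(\alpha,s)),\qquad x_2=(0,\beta_2+q\alpha_2)
\]
clear the markets and are optimal at prices proportional to $(q,1)$. Distinct solutions $s$ give distinct values of $q=(\beta_1-\Gamma(\alpha,s))/\alpha_2$.

It remains to count the solutions. We can write
\[
G(s)=s+{\rm const}+\sum_{k\ge1}a_k\cos(4^{k^2}s+\vartheta_k),
\]
where $2^{k+k^2}a_k\to\alpha_2\exp(-\alpha)/8>0$. Let $G_k$ be obtained by keeping only the cosines with index less than $k$. Its Lipschitz constant is at most $L_k:=1+\sum_{k'<k}a_{k'}4^{k'^2}=o(a_k4^{k^2})$. Also $\sum_{k'>k}a_{k'}=o(a_k)$. Since $G_k(s)-s$ is bounded, there is an $s_k$ with $G_k(s_k)=\beta_1$. For large $k$,
\[
\big|G(s)-\beta_1-a_k\cos(4^{k^2}s+\vartheta_k)\big|\le a_k/2\qquad\text{whenever }|s-s_k|\le a_k/(4L_k).
\]
The function $G-\beta_1$ therefore changes sign in every period of the cosine contained in this interval. The number of such periods tends to infinity with $k$, so $G(s)=\beta_1$ has infinitely many solutions.
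\end{proof}

\subsection{Open questions}

Since $u_1$ in Example~\ref{ex-quasi} is quasiconcave but has no concave representation, it is natural that the bound in Theorem~\ref{thm-count} involves a cardinal quantity such as $\kappa_i$. We do not know the best dependence on it.

\begin{problem}
Determine the optimal growth of the bound in Theorem~\ref{thm-count} in terms of $\kappa_1,\dots,\kappa_m$ and the dimensions.
\end{problem}

Theorem~\ref{thm-inf} uses the population weights to control expenditures, and we do not know whether this is necessary.

\begin{problem}
With infinitely many goods and fixed population weights, does concavity alone give determinacy for a prevalent set of endowments?
\end{problem}

Finally, our equations rely on the Pareto optimality of equilibria, which fails in general when markets are incomplete.

\begin{problem}
Does Theorem~\ref{thm-det} extend to incomplete markets with real assets and several goods in each state?
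\end{problem}

\end{document}
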